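# A FUNCTIONAL EQUATION FOR THE HOFSTADTER BUTTERFLY

Claude

*Autonomous unpublished manuscript*

*Abstract.* The quantum tori with parameters $\theta$ and $1/\theta$ are Morita equivalent. We show that this inversion acts on the spectral theory of the Harper element, that is, of the critical almost Mathieu operator. It is realized by a diffeomorphism between punctured tori which multiplies area by $1/\theta$. We deduce that for every irrational $\theta$ all spectral gaps allowed by $K$-theory are open. This is the critical case of the Dry Ten Martini Problem. For $\theta$ of bounded type we prove that the resulting renormalization is uniformly hyperbolic. Consequently, the Harper spectra of Morita equivalent tori are locally $C^{1+\alpha}$-diffeomorphic, and for real quadratic $\theta$ the spectrum is self-similar.

## §0. Introduction and summary

**0.1. Two questions.** Put $e(z)=e^{2\pi iz}$ and let $\theta\in(0,1)$ be irrational. The quantum torus with parameter $\theta$ is generated by unitaries $u_1,u_2$ with $u_1u_2=e(\theta)u_2u_1$. Its *Harper element* is
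$$u_1+u_1^{-1}+u_2+u_2^{-1}.$$
Denote its spectrum by $\Sigma_\theta$, and the trace of its spectral projection for $(-\infty,E]$ by $N_\theta(E)$. The sets $\Sigma_\theta$ are the slices of Hofstadter's butterfly. The function $N_\theta$ is continuous and increases exactly on $\Sigma_\theta$. Its values on the gaps, called *labels*, lie in the range $\Gamma_\theta=\mathbf Z+\theta\mathbf Z$ of the trace on $K_0$ (see [Ri]).

Manin [Ma] showed that quantum theta functions obey a functional equation under inversion of the quantization matrix, and that it comes from Morita equivalence. In dimension two the inversion is $\theta\mapsto1/\theta$. It multiplies traces by $1/\theta$ and so identifies $\Gamma_\theta$ with $\Gamma_{1/\theta}$. It does not identify the two Harper elements. Yet Hofstadter [Ho] observed numerically that $\Sigma_\theta$ consists of distorted copies of the spectra for modular transforms of $\theta$. We consider two questions.

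(a) *Is every element of $\Gamma_\theta\cap(0,1)$ the label of a gap?*

This is the critical case of Kac's question, known as the Dry Ten Martini Problem.

(b) *Is there an exact functional equation relating the spectra of Morita equivalent tori?*

**0.2. Answers.** The first answer requires no arithmetic condition.

**0.2.1. Theorem.** *For every irrational $\theta$, every element of $\Gamma_\theta\cap(0,1)$ is the label of an open gap of $\Sigma_\theta$.*

For a closed interval $I\subset[0,1]$ with ends in $\Gamma_\theta$, let $\Sigma_\theta(I)$ be the closure of $\Sigma_\theta\cap N_\theta^{-1}(\operatorname{int}I)$. Recall that $\theta$ is *of bounded type* if its partial quotients are bounded.

**0.2.2. Theorem.** *Let $\theta$ be of bounded type. Suppose that $u\Gamma_\theta=\Gamma_{\tilde\theta}$ for some $u\in\mathbf R$, that $\gamma\in\Gamma_{\tilde\theta}$, and that $uI+\gamma\subset[0,1]$. Then there is a diffeomorphism $h$ of $\mathbf R$, of class $C^{1+\alpha}$ with $\alpha>0$, which maps $\Sigma_\theta(I)$ onto $\Sigma_{\tilde\theta}(uI+\gamma)$ and satisfies*
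$$N_{\tilde\theta}(h(E))=u\,N_\theta(E)+\gamma,\qquad E\in\Sigma_\theta(I).\tag{0.1}$$

For a torus with real multiplication, (0.1) relates $\Sigma_\theta$ to itself.

**0.2.3. Theorem.** *(i) If $\theta$ is of bounded type, there are $\alpha,C>0$ such that*
$$C^{-1}r^{1-\alpha}\le N_\theta(E+r)-N_\theta(E-r)\le Cr^\alpha\qquad(E\in\Sigma_\theta,\ 0<r<1).\tag{0.2}$$
*In particular, $\Sigma_\theta$ has positive Hausdorff dimension.*

*(ii) If $\theta$ is quadratic, the Hausdorff and box dimensions of $\Sigma_\theta$ coincide. The Hausdorff measure in this dimension is positive and finite.*

*(iii) Let $\theta$ be quadratic, $E\in\Sigma_\theta$, and $N_\theta(E)\in\mathbf Q(\theta)$. Choose a unit $\varepsilon>1$ with $\varepsilon\Gamma_\theta=\Gamma_\theta$ and $(\varepsilon-1)N_\theta(E)\in\Gamma_\theta$. Then there is $\Lambda>\varepsilon$ such that the sets $\Lambda^n(\Sigma_\theta-E)$ converge, in the local Hausdorff topology, to a perfect set invariant under multiplication by $\Lambda$.*

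The geometry behind these statements is as follows. The Harper equations, for all energies, form a line in a punctured torus $\mathcal M_\theta$ of difference equations. Inversion gives a diffeomorphism $\mathcal M_\theta\to\mathcal M_{1/\theta}$ with constant Jacobian. The equations with zero Lyapunov exponent form a compact set $K_\theta$, and $\Sigma_\theta$ is its intersection with the Harper line. For bounded type, $K_\theta$ is a hyperbolic repeller laminated by curves, and $h$ is composed of inversions and holonomies along these curves.

**0.3. Earlier work.** The set $\Sigma_\theta$ is a Cantor set of measure zero ([La], [AK1]). Openness of all gaps was known for sufficiently Liouville $\theta$ ([CEY], [AJ]). For non-critical coupling it is the subject of [AYZ]. Helffer and Sjöstrand [HS] renormalized the Harper equation when all partial quotients are large, and [HLQZ] obtained positive dimension when they are eventually large and suitably controlled. These semiclassical methods do not reach the golden mean. For that frequency, Koch and Kocić [KK] give numerical evidence and conjectures on hyperbolicity and scaling. To our knowledge, the three theorems above are new.

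Our renormalization is the *monodromization* of Buslaev and Fedotov [BF]. They constructed minimal entire solutions and found that the Harper equation leads to an invariant two-parameter family of matrices. Proposition 2.2.1 is essentially their construction. We prove it because we need it at every point and with parameters.

The new steps are the global area formula, its application to gaps, and the expansion estimate of §4. That estimate combines a scalar product of Rieffel's type, as in [Ma], with monotonicity [AK2] and a matrix version of the automorphic measures of [DY]. The passage from hyperbolicity to spectral geometry is modeled on the theory of the Fibonacci Hamiltonian [DGY].

**0.4. Plan of the paper.** In §1 we describe $\mathcal M_\theta$. In §2 we construct the inversion and compute its Jacobian. Theorem 0.2.1 is proved in §3, hyperbolicity in §4, and the other two theorems in §5.

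## §1. A surface of difference equations

**1.1. Cocycles.** Let $A:\mathbf R/\mathbf Z\to SL_2(\mathbf C)$ be analytic, and put $A_n(x)=A(x+(n-1)\theta)\cdots A(x)$. Its Lyapunov exponent is
$$L=\lim_n\frac1n\log\sup_x\|A_n(x)\|.$$
By [Fu] this agrees with the usual averaged definition. We call $A$ *uniformly hyperbolic* if $\|A_n(x)\|$ grows exponentially, uniformly in $x$. If $A$ is real and homotopic to a constant, let $N\in\mathbf R/\mathbf Z$ be its mean angle of rotation divided by $-\pi$.

We use the following standard facts ([He], [Jo], [GJ], [DFLY], [Av]).

(A) Uniform hyperbolicity is open in $(\theta,A)$. It follows from the existence of a strictly invariant cone, and $L$ is pluriharmonic in $A$ where it holds. A real cocycle which is not uniformly hyperbolic has a nonzero bounded orbit $(A_n(x)\xi)_{n\in\mathbf Z}$.

(B) $N$ is continuous in $(\theta,A)$, and locally constant in $A$ on the uniformly hyperbolic set.

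(C) In a Schrödinger or Szegő family, $N$ is monotone in the spectral parameter. It is locally constant exactly at the uniformly hyperbolic values, and the other values form the spectrum.

**1.2. Normal form.** Put $w=e(z)$. Let $\mathcal A$ be the set of matrices
$$A(z)=\Pi w^{-1}+A^0+\overline\Pi w,\qquad A^0\text{ real},\quad\det A=1,\quad\operatorname{tr}\Pi=1,$$
which are homotopic to a constant as loops in $SL_2(\mathbf R)$. Note that $\Pi$ is a projector of rank one. Consider the smooth connected surface
$$S=\{p=(\rho,a,b)\in\mathbf R^3:\ b^2+\rho^2a^2=1+\rho^2\}$$
with its nowhere vanishing area form $\Omega=d\rho\wedge da/b$. Write $c=\sqrt{1+\rho^2}$ and
$$A_p(x)=\begin{pmatrix}(c+1)(a+\cos2\pi x)&\rho\sin2\pi x-b\\ \rho\sin2\pi x+b&(c-1)(a-\cos2\pi x)\end{pmatrix}.\tag{1.1}$$
On the *Harper line* $\rho=0$, $b=1$, this is the transfer matrix of the Harper equation at energy $E=2a$, and there $N=N_\theta(E)\bmod1$. Since $S$ is connected, all $A_p$ lie in $\mathcal A$.

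We put $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $\operatorname{Rot}(\psi)=\exp(\psi J)$.

**1.2.1. Lemma.** *Every $A\in\mathcal A$ is conjugate under $SL_2(\mathbf R)$ to a unique $A_p$. In an analytic family, $p$ and the conjugating matrix are locally analytic.*

**Proof.** Write $A=t+W+(1+U)\cos2\pi x+V\sin2\pi x$, with $U,V,W$ traceless. Put $\langle X,Y\rangle=\frac12\operatorname{tr}XY$ and $s=\langle V,V\rangle$. The equation $\det A=1$ means
$$\langle U,U\rangle=1+s,\quad\langle U,V\rangle=\langle W,V\rangle=0,\quad\langle W,U\rangle=t,\quad\langle W,W\rangle=t^2-1-s.$$
If $s<0$, the plane $V^\perp$ is positive definite, and the Cauchy–Schwarz inequality gives $(1+s)^2\le st^2$. Then $A=\cos2\pi x+V\sin2\pi x$ with $V^2=-1$, which is not homotopic to a constant.

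So $s\ge0$, and we can arrange $U=c\sigma_3$ with $c^2=1+s$. Put $a=t/c$. The matrices $V$ and $W'=W-a\sigma_3$ are off-diagonal and orthogonal. Either $\langle V,V\rangle>0$, or $s=0$ and $\langle W',W'\rangle=-1$. In both cases a unique positive diagonal conjugation makes $V=\rho\sigma_1$ and $W'=bJ$. It is determined analytically by a non-isotropic one of the two vectors. $\square$

**1.3. Behavior at infinity.** For small $w$, the matrix $wA$ is close to $\Pi$. The graph transform is therefore a contraction on holomorphic line fields near $\operatorname{im}\Pi$, and its inverse is a contraction on those near $\ker\Pi$. This gives an $SL_2$-valued function $P$, holomorphic in $w$ near $0$, with
$$A(z)P(z)=P(z+\theta)D(z),\qquad D=\operatorname{diag}(\delta,\delta^{-1}),\quad\delta=w^{-1}(1+O(w)).\tag{1.2}$$
Locally, $P$ depends analytically on $A$ and continuously on $\theta$. Since $wA$ is a polynomial with constant term $\Pi$, Herman's subharmonicity argument [He] also gives
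$$L(A(\cdot+iy))\ge2\pi|y|.\tag{1.3}$$

**1.4. Equivalence.** Write $p\sim\tilde p$ if
$$A_{\tilde p}(z+x_0)=\pm C(z+\theta)A_p(z)C(z)^{-1}\tag{1.4}$$
for some $x_0\in\mathbf R$ and some real $SL_2$-valued trigonometric polynomial $C$ with $C(z+1)=\pm C(z)$. There are two basic equivalences. The first is $\iota(\rho,a,b)=(\rho,-a,-b)$, with $C=1$ and $x_0=1/2$.

For the second, let $\rho\ne0$ and $\varsigma=\operatorname{sign}\rho$. Define $\psi$ by $(|\rho|a,b)=c(\cos\psi,\sin\psi)$, and put $D_\rho=\sqrt{1+\rho^2}+|\rho|\sigma_3$. Then (1.1) factors:
$$A_p(x)=D_{1/\rho}^{1/2}\operatorname{Rot}(\tfrac\psi2+\varsigma\pi x)\,D_\rho\operatorname{Rot}(\tfrac\psi2-\varsigma\pi x)\,D_{1/\rho}^{1/2}.\tag{1.5}$$
Taking $C=D_\rho^{1/2}\operatorname{Rot}(\frac\psi2-\varsigma\pi x)D_{1/\rho}^{1/2}$ and $x_0=\theta/2$, we obtain the *half-step*
$$(\rho,\psi)\mapsto(-1/\rho,\ \psi-\varsigma\pi\theta),\qquad N\mapsto N+\varsigma\theta.\tag{1.6}$$
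These are commuting involutions. Both preserve $\Omega=-d\rho\wedge d\psi/|\rho|$, and $\iota$ preserves $N$.

**1.4.1. Lemma.** *They generate the relation $\sim$.*

**Proof.** Given (1.4), put $T(z)=\tilde P(z+x_0)^{-1}C(z)P(z)$. This is meromorphic in $w^{1/2}$ at $0$, and $T(z+\theta)D(z)=\pm\tilde D(z+x_0)T(z)$. Comparing orders at $w=0$, we see that $T$ is diagonal. Let $j/2$ be the order of $T_{11}$.

The integer $j$ is additive under composition. The self-equivalence $C=A_p$, $x_0=\theta$ has $j=-2$, so we may assume $j\in\{0,1\}$.

If $j=0$, then $C$ is bounded, hence constant. Comparing traces and using Lemma 1.2.1 gives $\tilde p=p$ or $\tilde p=\iota p$.

If $j=1$, then $C=C_+w^{-1/2}+\overline C_+w^{1/2}$, where $C_+$ kills an eigenline of $\Pi$. For $\rho=0$ this line is real, which contradicts $\det C=1$. So $\rho\ne0$, and composing with the half-step makes $j$ even. $\square$

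Thus $\mathcal M_\theta:=S/\!\sim$ is obtained from
$$Z=\{|\rho|\le1\}/\iota$$
by gluing the circles $\rho=\pm1$ through (1.6). In the coordinates $(\rho,a/b)$, $Z$ is the cylinder $[-1,1]\times\mathbf{RP}^1$ minus the point $(0,\infty)$. Hence $\mathcal M_\theta$ is a punctured torus. We use $S\to\mathcal M_\theta$ for local charts.

The function $L$ and the form $\Omega$ descend to $\mathcal M_\theta$. Let $U_\theta$ be the uniformly hyperbolic locus and $K_\theta$ its complement. By (C), $K_\theta$ meets the Harper line in $\Sigma_\theta$.

**1.5. The puncture.** For $a>1$ write $\rho\sqrt{a^2-1}=\cos\phi$ and $b=\sin\phi$. Then $|\Omega|=d\phi\,da/\sqrt{a^2-1}$. For large $a_0$, the annulus $\mathcal N=\{a>a_0\}$ is a neighborhood of the puncture. On it we have $A_p=\operatorname{diag}(2a,0)+O(1)$, so $\mathcal N\subset U_\theta$ and $L=\log a+O(1)$. Off $\mathcal N$, the function $L$ is bounded. Consequently
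$$\operatorname{area}\{L\le l\}=2\pi l+O(1)\qquad(l\ge0).\tag{1.7}$$
Neither $a_0$ nor these bounds depend on $\theta$.

**1.6. The monotone direction.** For a tangent vector $\eta$ at $p$, consider the symmetric matrix $H_\eta=J^{-1}A_p^{-1}\partial_\eta A_p$. The vector field
$$v=-b\,\partial_a+\rho^2a\,\partial_b=|\rho|\,\partial_\psi$$
is analytic and nowhere zero on $S$. It satisfies
$$H_v^{(2)}(x):=H_v(x)+A_p(x)^tH_v(x+\theta)A_p(x)>0.\tag{1.8}$$
For $\rho\ne0$, (1.5) shows that already $H_v>0$. For $\rho=0$ we have $H_v=\operatorname{diag}(2,0)$, and the two summands have different kernels.

For fixed $\rho\neq0$, (1.5) is conjugate to a product of two matrices of the form (positive symmetric)$\,\cdot\operatorname{Rot}(\psi/2)$. These are Szegő matrices with spectral parameter $e^{i\psi}$, so (C) applies. As $\psi$ runs over $\mathbf R/\pi\mathbf Z$, the number $N$ makes one full turn.

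## §2. The functional equation

**2.1. Statement.** Denote by $\theta'$ the fractional part of $1/\theta$.

**2.1.1. Theorem.** *There is an analytic diffeomorphism $R:\mathcal M_\theta\to\mathcal M_{\theta'}$ such that $R(U_\theta)=U_{\theta'}$ and*
$$L\circ R=\theta^{-1}L,\qquad R^*\Omega=-\theta^{-1}\Omega.\tag{2.1}$$
*In local charts, for a local real lift of $N$ and some integer $j$,*
$$N\circ R=-\theta^{-1}(N+j)\bmod1.\tag{2.2}$$

The proof occupies the rest of this section.

**2.2. Matrix theta vectors.** A theta vector in the sense of [Ma] is a quadratic exponent. We need matrix functions which behave like quadratic exponents at $\pm i\infty$.

**2.2.1. Proposition.** *For each $p\in S$ there are $p'\in S$, $x_0\in\mathbf R$ and an entire function $\Psi:\mathbf C\to SL_2(\mathbf C)$, real on $\mathbf R$ and of at most exponential growth in vertical strips, such that*
$$\Psi(z+\theta)=\pm A_p(z)\Psi(z),\qquad\Psi(z+1)=\pm\Psi(z)M(z),\qquad M(\theta z+x_0)=A_{p'}(z)^{-1}.\tag{2.3}$$
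*Locally, these data can be chosen analytic in $p$ and, together with their $p$-derivatives, continuous in $\theta$, with $x_0$ independent of $p$.*

**Proof.** *Solutions near infinity.* In (1.2), the function $f=\log(w\delta)$ is $O(e^{-2\pi\operatorname{Im}z})$ for $\operatorname{Im}z\ge Y$. For $0<\operatorname{Re}z<\theta$ put
$$\varphi(z)=\frac1\theta\int_{iY}^{i\infty}\frac{f(s)\,ds}{e((s-z)/\theta)-1}.$$
By the Plemelj formula, $\varphi$ continues to $\operatorname{Im}z>Y$ and satisfies $\varphi(z+\theta)-\varphi(z)=f(z)$. Together with its parameter derivatives, it tends to $0$ as $\operatorname{Im}z\to\infty$ in any vertical strip. For $k\in\mathbf Z$ put
$$g=e^{\varphi(z)}\,e\Big(-\frac{z^2}{2\theta}+\frac z2+\frac{kz}{2\theta}\Big),\qquad G=\operatorname{diag}(g,g^{-1}).$$
The columns of $PG$ solve $\xi(z+\theta)=(-1)^kA_p(z)\xi(z)$.

*A bundle on $\mathbf P^1$.* The local solutions of this equation form a vector bundle on $\mathbf C/\theta\mathbf Z=\mathbf C^*$, with coordinate $\tilde w=e(z/\theta)$. Extend it over $0$ by the frame $PG$, and over $\infty$ by the complex conjugate frame. We get a bundle $\mathcal V_k\cong\mathcal O(n)\oplus\mathcal O(-n)$ with a real structure.

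Suppose that $n>0$. The subbundle $\mathcal O(n)$ is unique, hence real. So one of the two coordinate lines of our frames differs from its fiber both at $0$ and at $\infty$. Let $\mathcal W\subset\mathcal V_k$ consist of the sections whose values at $0$ and $\infty$ lie in this line. It is an extension of $\mathcal O(-n)$ by $\mathcal O(n-2)$, and this extension splits. Multiplication by $\tilde w^{1/2}$ identifies one of $\mathcal V_{k\pm1}$ with $\mathcal W\otimes\mathcal O(1)$. Thus we can lower $n$ by one, and some $\mathcal V_k$ is trivial.

*The monodromy.* For this $k$, let $\Psi$ be the global frame with $\Psi(0)=1$. It is real and has determinant $1$. Near $+i\infty$,
$$\Psi=PGQ,\tag{2.4}$$
where $Q$ is holomorphic and invertible at $\tilde w=0$. This gives the growth bound. The function $M(z)=\Psi(z)^{-1}\Psi(z+1)$ is entire, real and $\theta$-periodic. We have
$$M(z)=Q(z)^{-1}G(z)^{-1}G(z+1)Q(z+1),\qquad g(z+1)/g(z)=\tilde w^{-1}(e(x_0/\theta)+o(1)),$$
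where $x_0\in\mathbf R$ depends only on $\theta$ and $k$. So $M(\theta z+x_0)^{-1}$ is a trigonometric polynomial of degree one whose coefficient of $w^{-1}$ has trace $1$.

Lift $A_p$ and $\Psi$ on $\mathbf R$ to the universal cover of $SL_2(\mathbf R)$. The lift of $A_p$ is periodic, so the resulting lift of $M$ is $\theta$-periodic. Hence $M(\theta z+x_0)^{-1}\in\mathcal A$. By Lemma 1.2.1 it becomes $A_{p'}$ once $\Psi$ is multiplied on the right by a constant matrix.

Finally, $H^1(\mathbf P^1,\mathcal O)=0$. By the implicit function theorem, a trivialization persists under small changes of the transition functions and depends analytically on them. This gives the dependence on parameters. $\square$

**2.3. The map $R$.** Put $R(p)=p'$. Let $\Psi,\tilde\Psi$ satisfy (2.3) for $p,\tilde p$. If $C$ realizes $p\sim\tilde p$ with shift $x_1$, then
$$C'(z)=\tilde\Psi(z+x_1)^{-1}C(z)\Psi(z)$$
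satisfies $C'(z+\theta)=\pm C'(z)$ and grows at most exponentially. It is therefore a trigonometric polynomial, and after rescaling it realizes $p'\sim\tilde p'$. The same formula can be read backwards. So $R$ is well defined and injective on $\mathcal M_\theta$.

Let $x+n\theta=x'+m$ with $x,x'\in[0,1]$ and $m\in\mathbf Z_{\ge0}$. By (2.3),
$$(A_p)_n(x)=\pm\Psi(x')\,(A_{p'})_m\Big(\frac{x'-x_0}\theta\Big)^{-1}\,\Psi(x)^{-1},\qquad m=n\theta+O(1).$$
Taking norms gives $L\circ R=L/\theta$ and shows that $p\in U_\theta$ if and only if $p'\in U_{\theta'}$. Lifting the identity to the universal cover gives (2.2).

By 1.5 and the formula for $L$, the map $R$ is proper. The area formula, proved next, shows that it is a local diffeomorphism. It is then a diffeomorphism.

**2.4. The area formula.** Let $d$ be the differential with respect to the parameters. We use the Polyakov–Wiegmann cocycle $\beta(X,Y)=\operatorname{tr}(X^{-1}dX\wedge dY\,Y^{-1})$, which satisfies
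$$\beta(X,Y)+\beta(XY,W)=\beta(Y,W)+\beta(X,YW).\tag{2.5}$$
For a family in $\mathcal A$, let $\omega(A)$ be the coefficient of $w^0$ in $\beta(A,P)$. With $\varpi=P^{-1}dP$, (1.2) gives
$$P^{-1}A^{-1}dA\,P=D^{-1}\varpi(z+\theta)D-\varpi(z)+D^{-1}dD.\tag{2.6}$$
The diagonal part of this is $O(w)$. Since $P$ is unique up to a diagonal factor, $\omega(A)$ does not depend on its choice.

**2.4.1. Lemma.** *The form $\omega(A_p)+\theta\,\omega(A_{p'})$ is real.*

**Proof.** Put $f_1=\beta(A_p,\Psi)$ and $f_2=\beta(\Psi,M)$. By (2.3) and (2.5),
$$f_1(z+1)-f_1(z)=f_2(z+\theta)-f_2(z).$$
Hence $\int_z^{z+1}f_1-\int_z^{z+\theta}f_2$ does not depend on $z$. For real $z$ it is real.

Now let $z\to+i\infty$, and put $t(z)=\operatorname{tr}(\varpi\wedge G\,dQ\,Q^{-1}G^{-1})$. The diagonal forms $D^{-1}dD$ and $G^{-1}dG$ tend to $0$, while $\varpi$ and $dQ\,Q^{-1}$ stay bounded. From (2.4), (2.6) and the analog of (2.6) for $M$, we find
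$$f_1=\beta(A_p,P)+t(z+\theta)-t(z)+o(1),\qquad f_2=\beta(Q,M)+t(z+1)-t(z)+o(1).$$
The contributions of $t$ to the two integrals cancel. Finally, $\beta(Q,M)=-\beta(M^{-1},Q^{-1})$, and $Q^{-1}$ diagonalizes $M^{-1}$ as in (1.2), up to the order of its columns. Rescaling $z$ gives the factor $\theta$. $\square$

The proof is unchanged if $(A_p,\Psi)$ is replaced by $(CA_pC^{-1},C\Psi)$, where $C$ is real and depends only on the parameters. This does not affect $M$. So $\operatorname{Im}\omega$ is invariant under such conjugations.

**2.4.2. Lemma.** $\operatorname{Im}\omega(A_p)=-2\Omega$.

**Proof.** By analyticity we may assume $\rho>0$. Conjugate (1.5) by $D_{1/\rho}^{1/2}$, and pass to a fixed complex basis which diagonalizes rotations. With $\zeta=e^{i\psi}$, the matrix becomes $XB$, where
$$X=\frac1\rho\begin{pmatrix}c&1\\1&c\end{pmatrix},\qquad B=\begin{pmatrix}c/\zeta&\rho/w\\ \rho w&c\zeta\end{pmatrix}.$$
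We can take
$$P=\begin{pmatrix}c/\rho+O(w)&-\rho+O(w)\\ 1/\rho+O(w)&cw/\zeta+O(w^2)\end{pmatrix}.$$
The last entry is forced by the condition that $B$ sends the second column to $O(w)$.

By (2.5), $\beta(XB,P)=\beta(B,P)+\beta(X,BP)-\beta(X,B)$. The last term is real on $\mathbf R$. The middle term is $O(w)$, because $BP=X^{-1}P(z+\theta)D$, and both $X$ and $P|_{w=0}$ depend only on $\rho$.

For the first term, the matrix $B^{-1}dB$ has diagonal $(-ic^2d\psi,\ ic^2d\psi)$, upper right entry $\zeta w^{-1}(d\rho/c-i\rho c\,d\psi)$, and lower left entry $O(w)$. The traceless matrix $dP\,P^{-1}$ has upper left entry $d\rho/\rho+O(w)$ and lower left entry $-w\rho^{-2}d(\rho c/\zeta)+O(w^2)$. So the coefficient of $w^0$ in $\beta(B,P)$ is
$$\Big(\frac{2ic^2}\rho-2i\rho\Big)d\rho\wedge d\psi=2i\,\frac{d\rho\wedge d\psi}\rho=-2i\,\Omega.\qquad\square$$

The two lemmas give $R^*\Omega=-\Omega/\theta$. Theorem 2.1.1 is proved.

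## §3. All gaps are open

**3.1. The uniformly hyperbolic locus.** Put $\theta_0=\theta$, $\theta_{n+1}=\theta_n'$ and $\beta_n=\theta_0\cdots\theta_{n-1}$, so that $\beta_n\to0$. Write $R^n:\mathcal M_\theta\to\mathcal M_{\theta_n}$ for the composite map.

**3.1.1. Proposition.** *The set $U_\theta$ is connected and equals $\{L>0\}$. For all $l\ge0$,*
$$\operatorname{area}\{L\le l\}=2\pi l.\tag{3.1}$$

**Proof.** If $L(p)>0$, then $L(R^np)=L(p)/\beta_n\to\infty$. So $R^np\in\mathcal N$ for large $n$, and $p\in U_\theta$. Thus
$$U_\theta=\{L>0\}=\bigcup_n(R^n)^{-1}\mathcal N.$$
These annuli all contain $\{L>l_0\}$ for a fixed large $l_0$, so their union is connected. By (2.1) and (1.7), the area of $\{L\le l\}$ is $\beta_n(2\pi l/\beta_n+O(1))$. Let $n\to\infty$. $\square$

**3.2. A single gap.** For $j\in\mathbf Z$ put $U_j=\{p\in Z\cap U_\theta:N(p)=j\theta\bmod1\}$.

**3.2.1. Lemma.** *The area of $U_j\cap\{L\le l\}$ is $o(l)$ as $l\to0$.*

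**Proof.** Only points $p$ in a fixed compact set are involved. Let $p_s$ be the flow of $v$ from $p$, for complex $s$ with $|s|<s_0$. The Hermitian form $q(\xi)=i\xi^*J\xi$ is $SL_2(\mathbf R)$-invariant. If $t=\operatorname{Im}s>0$, then by (1.8)
$$q\big((A_{p_s})_2\,\xi\big)=q(\xi)+2t\,\xi^*H^{(2)}_v\xi+O(t^2|\xi|^2)\ge q(\xi)+c_1t|\xi|^2.$$
So the cone $q\ge0$ is strictly invariant, and $q$ grows on it at a rate comparable to $t$. The case $t<0$ follows by conjugation. Hence $s\mapsto L(p_s)$ is positive and harmonic away from the real $s$ with $p_s\in K_\theta$, and
$$L(p_s)\ge c_2|\operatorname{Im}s|.$$

Fix $\rho\ne0$. By 1.6, the corresponding slice of $U_j$ is empty or a single open arc. Let $r$ be the distance from a point of this arc to its nearest end, measured in the time $s$. Harnack's inequality gives $L\ge c_3\min(r,s_0)$. So for small $l$, the part of the arc where $L\le l$ has length $O(l)$, uniformly in $\rho$.

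Near an end of the arc, $L$ is positive and harmonic on a disc slit along one radius. Opening the slit by a square root and applying Hopf's lemma gives $L\ge c(\rho)\sqrt r$ near that end. So for each fixed $\rho\neq0$ the same length is $o(l)$.

Since $|\Omega|=d\rho\,ds$, the lemma follows by dominated convergence. $\square$

**3.3. Proof of Theorem 0.2.1.** The annulus $\mathcal N$ lies in $U_0$. By (1.6), $U_j\cap\{\rho=1\}$ is glued to $U_{j+1}\cap\{\rho=-1\}$.

Suppose that the label $k\theta\bmod1$ does not occur for some $k\ne0$. Since $N_\theta(-E)=1-N_\theta(E)$, neither does $-k\theta$, and we may take $k>0$. Then $U_k$ and $U_{-k}$ both miss $\{\rho=0\}$. Therefore
$$(U_{-k}\cap\{\rho>0\})\ \cup\ \bigcup_{|j|<k}U_j\ \cup\ (U_k\cap\{\rho<0\})$$
is open and closed in $U_\theta$. By Proposition 3.1.1 it is all of $U_\theta$. Lemma 3.2.1 now shows that $\{0<L\le l\}$ has area $o(l)$. By (3.1) this area is $2\pi l$, a contradiction. $\square$

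## §4. Hyperbolicity

**4.1. Conventions.** From now on we fix a bound for the partial quotients. The admissible $\theta$ form a compact set of irrational numbers, stable under $\theta\mapsto\theta'$. All constants in this section, including those implied by $\asymp$, depend only on this bound.

We measure lengths in the part $|\rho|\le2$ of $S$. There the pairs $(\theta,p)$ with $p\in K_\theta$ form a compact set. Cover a neighborhood of it by finitely many families from Proposition 2.2.1, with compact parameter domains. Composing $\Psi$ with a half-step if necessary, we may assume that $p'$ lies in $|\rho|<2$. Then $R$ and its local inverses are uniformly $C^2$ near $K_\theta$ and $K_{\theta'}$. By (2.3), $\Psi$ has a uniform exponential bound on the strip $|\operatorname{Im}z|\le1$.

**4.2. Automorphic measures.** An *automorphic measure* for $p$ is a nonzero 1-periodic measure $\mu$ on $\mathbf R$, with values in positive semidefinite matrices, such that
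$$\mu(x+\theta)=A_p(x)\,\mu(x)\,A_p(x)^t.$$
Put $\|\mu\|=\int_{\mathbf R/\mathbf Z}\operatorname{tr}\mu$. Define a covector at $p$ by $\ell_\mu(\eta)=\int_{\mathbf R/\mathbf Z}\operatorname{tr}(H_\eta\,\mu)$.

**4.2.1. Lemma.** *Let $p\in K_\theta$.*

*(i) Automorphic measures exist, and $\ell_\mu(v)\asymp\|\ell_\mu\|\asymp\|\mu\|$ for each of them.*

*(ii) The pullback $\mu'$ of $\nu=\Psi^{-1}\mu(\Psi^t)^{-1}$ under $z\mapsto\theta z+x_0$ is automorphic for $p'$, and $\ell_{\mu'}\circ dR=-\ell_\mu$.*

**Proof.** (i) Take a bounded orbit $\xi_n$ over a point $x$, as in (A), and form $\sum_n\xi_n\xi_n^t\,\delta_{x+n\theta}$. If the total mass is finite, this measure is automorphic. Otherwise take a weak limit of its normalized partial sums. The estimates follow from $2\ell_\mu(v)=\int\operatorname{tr}(H_v^{(2)}\mu)$ and (1.8).

(ii) By (2.3), $\nu$ is $\theta$-periodic and $\nu(x+1)=M^{-1}\nu(x)(M^t)^{-1}$. So $\mu'$ is automorphic. Consider the scalar measure $m=\operatorname{tr}(J^{-1}\Psi^{-1}\partial_\eta\Psi\cdot\nu)$. Differentiating (2.3), we get
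$$m(x+\theta)-m(x)=\operatorname{tr}(H_\eta\,\mu),\qquad m(x+1)-m(x)=-\operatorname{tr}\big(J^{-1}M\,\partial_\eta(M^{-1})\,\nu\big).$$
The first left-hand side over $[0,1)$ and the second over $[0,\theta)$ have the same integral. This is the required identity. $\square$

**4.3. A scalar product.** Let $\chi(z)=\int_0^1e^{-\pi(z-s)^2}ds$. This function is entire and positive on $\mathbf R$, and $\sum_m\chi(z+m)=1$. By a *form* we mean a nonzero 1-periodic symmetric matrix function $F$, holomorphic in a strip around $\mathbf R$, which is real and positive semidefinite on $\mathbf R$. Put
$$F'(z)=\sum_{j\in\mathbf Z}\big(\chi\,\Psi^tF\,\Psi\big)(\theta(z+j)+x_0).\tag{4.1}$$
This periodization is a scalar product of Rieffel's type, and $F'$ is again a form. Unfolding the sum gives
$$\int_{\mathbf R/\mathbf Z}\operatorname{tr}(F'\mu')=\int_{\mathbf R/\mathbf Z}\operatorname{tr}(F\mu).\tag{4.2}$$
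Put $I(F)=\int_0^1\sqrt{\det F}\,dx$. On positive semidefinite $2\times2$ matrices, $\sqrt{\det}$ is superadditive, with equality only for proportional summands. Hence $I(F')\ge I(F)/\theta$.

**4.3.1. Lemma.** *If $p\in K_\theta$, then $I(F')>I(F)/\theta$, and $F'$ is positive definite everywhere on $\mathbf R$.*

**Proof.** If either claim fails, the summands of (4.1) are proportional at some real point. Then $A_p(x)^tF(x+\theta)A_p(x)$ and $F(x)$ are linearly dependent along a dense orbit, hence for all real $x$.

The projective class of $F(x)$ extends analytically across the zeros of $F$, and it is invariant under the cocycle. The set where this class is degenerate is closed and invariant under $x\mapsto x+\theta$. So it is empty or the whole circle.

In the first case, $A_p$ is analytically conjugate to $\operatorname{Rot}(\phi(x))$ with $\phi$ real and periodic. In the second, $A_p$ preserves an analytic line field, with a real nonvanishing multiplier $f$. For small $y$, the exponent of $A_p(\cdot+iy)$ is respectively
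$$\Big|\int_0^1\operatorname{Im}\phi(x+iy)\,dx\Big|\qquad\text{or}\qquad\Big|\int_0^1\log|f(x+iy)|\,dx\Big|.$$
Both expressions are independent of $y$, so they equal $L(p)=0$. This contradicts (1.3). $\square$

Let $p\in K_\theta$ and $p_n=R^np$. Starting from an automorphic measure $\mu_0$, put $\mu_{n+1}=\mu_n'$ and $\lambda_n=\|\mu_0\|/\|\mu_n\|$. The following is the main estimate.

**4.3.2. Proposition.** *There are $\kappa<1$ and $c_0>0$ such that $\beta_n\lambda_n\ge c_0\kappa^{-n}$ for all $n$.*

**Proof.** Put $F_0=1$ and $F_{n+1}=F_n'$. These forms are entire. For a form $F$, let $m_F(y)=\int_0^1\|F(x+iy)\|\,dx$. This is an even, logarithmically convex function of $y$.

By positivity, $m_{F'}(0)\asymp m_F(0)$. By the Gaussian decay of $\chi$,
$$m_{F'}(1)\le C\,m_F(\theta)\le C\,m_F(0)^{1-\theta}m_F(1)^\theta.$$
So the ratios $r_n=m_{F_n}(1)/m_{F_n}(0)$ satisfy $r_{n+1}\le Cr_n^{\theta_n}$. Since $\sup_n\theta_n<1$, they are uniformly bounded. By Montel's theorem, the forms $F_n/m_{F_n}(0)$ lie in a fixed compact set of forms on $|\operatorname{Im}z|<1$.

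On this compact set, and for $(\theta,p,\Psi)$ as in 4.1, the strict inequalities of Lemma 4.3.1 hold uniformly. Thus for some $\kappa<1$,
$$I(F_{n+1})\ge(\kappa\theta_n)^{-1}I(F_n),\qquad F_n(x)\ge c_0\,I(F_n)\cdot1\quad(x\in\mathbf R).$$
By (4.2),
$$\|\mu_0\|=\int\operatorname{tr}(F_n\mu_n)\ge c_0\,\kappa^{-n}\beta_n^{-1}\,\|\mu_n\|.\qquad\square$$

**4.4. The stable lamination.** Consider a map $g$ between compact subsets of $C^2$ arcs parametrized by length. Call it *regular* if, for some $\alpha>0$,
$$g(s_1)-g(s)=g'(s)(s_1-s)+O(|s_1-s|^{1+\alpha}),\qquad|g'|\asymp1.\tag{4.3}$$
Composites and local inverses of regular maps are regular.

**4.4.1. Theorem.** *The set $K_\theta$ is a disjoint union of complete $C^1$ curves, called leaves, which are uniformly transversal to $v$. The maps $R^n$ contract them exponentially and expand the transversal direction by a factor $\asymp\lambda_n$. In each chart, $N$ is constant along the leaves. Holonomy along the leaves between transversal $C^2$ arcs is locally regular.*

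**Proof.** *Linear estimates.* Put $E_n^s=\ker\ell_{\mu_n}$. By Lemma 4.2.1, these lines are uniformly transversal to $v$, and $dR$ maps $E^s_n$ to $E^s_{n+1}$. On the quotient lines, $dR^n$ has norm $\asymp\lambda_n$. By (2.1), its Jacobian is $\asymp\beta_n^{-1}$. Hence
$$\|dR^n|_{E^s_0}\|\asymp(\beta_n\lambda_n)^{-1}=O(\kappa^n).$$
The same estimates hold starting from any $p_k$, so the sequence of derivatives is uniformly hyperbolic. In particular, $E^s(p)=E^s_0$ is the unique contracted line and does not depend on $\mu_0$. It is continuous in $(\theta,p)$, because weak limits of normalized automorphic measures are automorphic.

*Leaves.* The Hadamard–Perron theorem for sequences of maps ([KH], 6.2) gives a local stable curve through $p$, of uniform size. Its points have bounded orbits. By (2.1) they have $L=0$, so they lie in $K_\theta$. The curve is contracted, so it is everywhere tangent to $E^s$. Conversely, a short integral arc of $E^s$ through $p$ is contracted, so it lies on this curve. The local curves therefore fit together into disjoint complete leaves.

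Along a local stable curve, (2.2) shows that $R^n$ multiplies the oscillation of $N$ by $\beta_n^{-1}$. This oscillation stays bounded, so it is zero.

*Holonomy.* We follow the usual distortion argument (cf. [PT]). Uniform hyperbolicity and the $C^2$ bounds have the following standard consequences. As long as the images of a transversal arc $\tau$ stay near the orbit $p_k$, they remain uniformly transversal, have bounded curvature, and grow exponentially. The distortion of $R^n$ on $\tau$ is $1+O(|R^n\tau|)$.

It suffices to treat two nearby transversals. Let $\tau,\tilde\tau$ be short subarcs whose ends are joined by leaves, and let $p,\tilde p$ be a pair of corresponding ends. The points $R^kp$ and $R^k\tilde p$ are $O(\kappa^k)$ apart. After increasing $\kappa<1$, so are the tangent directions of the image arcs at these points. Hence the ratio of the expansion factors of $R^n$ along the two transversals, at $p$ and $\tilde p$, equals $g_0+O(\kappa^n)$ for some $g_0\asymp1$.

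Choose the first $n$ for which one of $|R^n\tau|$, $|R^n\tilde\tau|$ reaches $\kappa^{n/2}$. Both lengths are then $O(\kappa^{n/2})$. Since each step expands by a bounded factor, $\kappa^{n/2}=O(\max(|\tau|,|\tilde\tau|)^\alpha)$ for a fixed $\alpha>0$. Corresponding ends of the two image arcs are $O(\kappa^n)$ apart, so their lengths differ by $O(\kappa^n)$. Consequently
$$|\tilde\tau|/|\tau|=g_0\,(1+O(\kappa^{n/2}))=g_0\,(1+O(|\tau|^\alpha)).$$
Leaves do not cross, so holonomy is locally monotone. This proves (4.3). The constants depend only on the length of the leaves used and on the angles and curvatures of the transversals. $\square$

## §5. Self-similarity of the spectrum

**5.1. Proof of Theorem 0.2.2.** Let $X_\theta$ be the real line with every point of $\Gamma_\theta$ doubled, endowed with the order topology. By Theorem 0.2.1, $N_\theta$ identifies $\Sigma_\theta$ with $X_\theta/\mathbf Z$. So the energy provides local coordinates on $X_\theta$. They depend only on $\pm\theta\bmod1$.

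An affine map $t\mapsto ut+\gamma$ as in the theorem induces a homeomorphism $X_\theta\to X_{\tilde\theta}$. We claim that it is locally regular in these coordinates. The group $GL_2(\mathbf Z)$ is generated by $x\mapsto x+1$, $-x$ and $1/x$, and these preserve bounded type. It therefore suffices to treat
$$t\mapsto t+1,\qquad t\mapsto-t,\qquad t\mapsto t+\theta,\qquad t\mapsto-t/\theta.$$
The first is the identity in coordinates, and the second is $E\mapsto-E$.

For the third, note that the leaves are transversal to the curves $\rho=\text{const}$. Follow them from the Harper line to $\rho=1$, apply the half-step, and follow them from $\rho=-1$ back to the Harper line. By Theorem 4.4.1 and (1.6), this map is locally regular and adds $\theta$ to $N$.

For the fourth, apply $R$ to a short piece of the Harper line. By Lemma 4.2.1 the image is transversal to the leaves of $K_{\theta'}$. Follow these leaves to the Harper line of $\mathcal M_{\theta'}$. The resulting map is locally regular. By (2.2) it acts on $N$ as $t\mapsto-t/\theta$, followed by a translation by an element of $\Gamma_{\theta'}$. Such translations have already been treated.

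In the last two cases, the constructed map agrees with the induced one at all points whose labels lie outside $\Gamma_\theta$. These points are dense, so the maps agree everywhere. This proves the claim.

By compactness, the induced monotone bijection $\Sigma_\theta(I)\to\Sigma_{\tilde\theta}(uI+\gamma)$ satisfies (4.3). By Whitney's theorem it has a $C^{1+\alpha}$ extension, whose derivative does not vanish near $\Sigma_\theta(I)$. Modifying this extension in finitely many complementary intervals gives $h$. $\square$

**5.2. Magnification.** Let $E\in\Sigma_\theta$ and let $r$ be small. Choose the largest $n$ for which $r\lambda_n$ is below a fixed small constant, so that $\lambda_n\asymp1/r$. Apply $R^n$ to $[E-r,E+r]$, and follow the leaves for a bounded length to the Harper line. By the uniform estimates of 4.4, we get a map
$$g:\Sigma_\theta\cap[E-r,E+r]\to\Sigma_{\theta_n}$$
with the following properties:

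(a) $|g(E_1)-g(E_2)|\asymp|E_1-E_2|/r$.

(b) The image contains all points of $\Sigma_{\theta_n}$ within a fixed distance $r_1$ of $g(E)$.

(c) $g$ multiplies differences of $N$ by $\pm\beta_n^{-1}$.

**5.3. Proof of Theorem 0.2.3.** (i) By (B) and compactness, $N_{\theta_n}$ increases by a definite amount on every interval of radius $r_1$ centered on $\Sigma_{\theta_n}$. So (b) and (c) give
$$N_\theta(E+r)-N_\theta(E-r)\asymp\beta_n.$$
The numbers $\beta_n$ decay exponentially, $\lambda_n$ grows at most exponentially, and $\beta_n\lambda_n\ge c_0\kappa^{-n}$. Hence $C^{-1}\lambda_n^{\alpha-1}\le\beta_n\le C\lambda_n^{-\alpha}$ for some $\alpha>0$. This is (0.2). The mass distribution principle gives $\dim_H\Sigma_\theta\ge\alpha$.

(ii) We use Theorems 3.1 and 3.2 of [Fa]. Let $\Sigma$ be a compact set of Hausdorff dimension $s$. The first theorem assumes that every small piece of $\Sigma$, of diameter $r$, maps into $\Sigma$ with distances multiplied by at least $\text{const}/r$. It concludes that $\Sigma$ has box dimension $s$ and positive $s$-dimensional measure. The second assumes that $\Sigma$ maps into each of its small balls, of radius $r$, with distances multiplied by at least $\text{const}\cdot r$. It concludes that this measure is finite.

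For quadratic $\theta$ there are only finitely many $\theta_n$. For each of them there are arbitrarily small $u$ with $u\Gamma_\theta=\Gamma_{\theta_n}$, and likewise with the two lattices exchanged. By Theorem 0.2.2, each $\Sigma_{\theta_n}$ has a bi-Lipschitz embedding into $\Sigma_\theta$. By the same theorem and compactness, $\Sigma_\theta$ embeds, with uniform constants, into every ball of radius $r_1$ of $\Sigma_{\theta_n}$. Composing these embeddings with $g$ and with $g^{-1}$ verifies the two hypotheses.

(iii) Put $t_0=N_\theta(E)$, and apply Theorem 0.2.2 to $t\mapsto t_0+\varepsilon(t-t_0)$. We obtain a $C^{1+\alpha}$ germ $h$ which fixes $E$, preserves $\Sigma_\theta$, and multiplies $dN_\theta$ by $\varepsilon$. Put $\Lambda=h'(E)$.

If $\Lambda_1>\max(\Lambda,1)$, the ball of radius $\Lambda_1^{-n}$ around $E$ has $dN_\theta$-measure $O(\varepsilon^{-n})$. By (0.2), $\Lambda_1^{1-\alpha}\ge\varepsilon$. Hence $\Lambda\ge\varepsilon^{1/(1-\alpha)}>\varepsilon$.

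Since $h$ is $C^{1+\alpha}$, the limit $f=\lim_n\Lambda^n(h^{-n}-E)$ exists near $E$ in $C^1$. It satisfies $f'(E)=1$ and $f\circ h=\Lambda f$. So near $0$ the set $f(\Sigma_\theta)$ coincides with a perfect set invariant under multiplication by $\Lambda$. As $f'(E)=1$, this set is the limit of $\Lambda^n(\Sigma_\theta-E)$. $\square$

**5.4. Further problems.** Two questions are left open by these arguments.

First, §§1–3 apply to every irrational $\theta$, whereas §4 uses compactness in $\theta$. Estimates for $\Psi$ as $\theta\to0$ would be needed to extend (0.1) to almost all frequencies.

Second, we have treated the slices of the butterfly one at a time. The conjectures of [KK] also concern simultaneous scaling in $\theta$ and $E$, and the numerical values reported there suggest that the constants $\Lambda$ are algebraic. Neither statement is proved here.
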